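\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Learning Convex Bodies via Smoothed Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The uniform distribution on a convex body is the most basic example of a multivariate unimodal distribution. We consider the problem of learning such a distribution on $\R^d$ from independent samples, with no assumption on the body. Our goal is an algorithm whose \emph{running time} depends on the dimension almost as mildly as information theory permits. For small constant error the known algorithms take time $2^{\Omega(d\log d)}$, while the sample lower bound is $2^{\Omega(d)}$.

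We give an algorithm that runs in time $2^{O(d\log\log d)}$ for every constant error. For error $\eps$ it draws $n=(O(\log(d/\eps))/\eps)^{d/2}\cdot\poly(1/\eps)$ samples and runs in time $O(n^3)$. When $\eps\le 1/\log d$, this time is polynomial in the number of samples that any learner needs. The same bounds hold for an arbitrary log-concave distribution if each sample comes with its unnormalized density value. In particular they hold for a known log-concave distribution truncated to an unknown convex set of arbitrarily small mass.

The algorithm learns a map that generates the body from Gaussian noise. We show that smoothing the Knothe map of any convex body gives an accurate generator of low degree. We then show that one sample from the body yields an unbiased estimate of a direction in which a bad generator improves.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper studies the following unsupervised learning problem. An algorithm receives independent uniform samples from an unknown convex body $K\subset\R^d$. It must output a set $H$ with $\vol(H\triangle K)\le\eps\cdot\vol(K)$, so that the uniform distributions on $H$ and $K$ are $\eps$-close in total variation distance. The body need not be smooth, symmetric or polyhedral, and the algorithm cannot make membership queries.

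As described below, $(\Omega(1)/\eps)^{(d+1)/2}$ samples are necessary for this task. The known algorithms take time $(d/\eps)^{O(d)}$, and they need $d^{\Omega(d)}$ samples even for constant $\eps$. Our main contribution is an algorithm in which the factor $d$ in the base is replaced by a logarithm, both in the number of samples and in the running time.

\subsection{Background and relation to previous work}\label{sec:background}

Computationally efficient density estimation under shape restrictions is well understood on the line. Birg\'e \cite{Bir87} treated monotone distributions, Daskalakis, Diakonikolas and Servedio \cite{DDS12} treated $k$-modal distributions, and piecewise polynomial methods now handle most univariate classes \cite{CDSS14,ADLS17}. The authors of \cite{DDS12} proposed efficient learning of multivariate and log-concave distributions as directions for further work. Uniform distributions on convex bodies belong to both families.

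The problem of learning a convex body from uniform samples was raised by Frieze, Jerrum and Kannan \cite{FJK96}. Goyal and Rademacher \cite{GR09} proved that it requires $2^{\Omega(\sqrt{d/\eps})}$ samples, and Kur, Dagan and Rakhlin \cite{KDR19} raised the bound to $2^{\Omega(d)}$. On the positive side, Diakonikolas, Kane and Stewart \cite{DKS17} showed that $O(d/\eps)^{(d+5)/2}\log^2(1/\eps)$ samples suffice for every log-concave density, and asked for an algorithm that runs in time polynomial in the sample complexity. Axelrod et al.\ \cite{ADSSV19} showed how to compute the log-concave maximum likelihood estimator in time polynomial in the number of samples.

The maximum likelihood estimator is supported on the convex hull of the samples, and this is an obstacle in high dimension. For fixed $\eps$, a polytope inside the Euclidean ball that covers a $1-\eps$ fraction of it has $2^{\Omega(d\log d)}$ vertices \cite{GRS97}; see \cite{GHK26} for a recent account. With $d^{o(d)}$ samples the hull therefore misses almost all of the ball. A faster algorithm has to extrapolate beyond its data.

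\subsection{Our Results}

Our main result is the following algorithm.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and an algorithm with the following guarantee. Let $K\subset\R^d$ be any convex body, let $\eps,\delta\in(0,1/2)$, and put
\[
n=\left(\frac{C\log(d/\eps)}{\eps}\right)^{d/2}\cdot\frac{1}{\eps^{C}} .
\]
The algorithm draws $O(n\log(1/\delta))$ uniform samples from $K$ and runs in expected time $O(n^3\log^2(1/\delta))$. With probability at least $1-\delta$ it outputs a description of a set $H$ such that
\[
\vol(H\triangle K)\le \eps\cdot\vol(K),
\]
and such that testing membership in $H$ and sampling uniformly from $H$ take expected time $O(n^2)$.
\end{theorem}

This should be compared with the lower bound mentioned above. It is proved in \cite{KDR19} for the squared Hellinger distance, which is at most the total variation distance.

\begin{proposition}[{\cite[Theorem 1]{KDR19}}]\label{prop:lower}
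There is an absolute constant $c>0$ such that, for $d\ge2$, any estimator that learns the uniform distribution on every convex body in $\R^d$ with expected total variation error $\eps$ uses at least $(c/\eps)^{(d+1)/2}$ samples.
\end{proposition}

For constant $\eps$, our running time is thus $2^{O(d\log\log d)}$, against a lower bound of $2^{\Omega(d)}$. We know of no earlier algorithm that runs in time $d^{o(d)}$. For $\eps\le1/\log d$ (and below a small constant) the running time is $(1/\eps)^{O(d)}$, which is optimal up to a polynomial. The earlier algorithms achieve this only for $\eps\le d^{-\Omega(1)}$.

A standard lifting extends the theorem to all log-concave distributions, provided that the density is known at the sample points.

\begin{corollary}\label{cor:lc}
Let $f$ be any log-concave density on $\R^d$, and let $c>0$ be unknown. Given independent pairs $(X,cf(X))$ with $X\sim f$, one can output a sampler for a distribution within total variation distance $\eps$ of $f$, with the confidence, sample and time bounds of Theorem~\ref{thm:main} (for a larger $C$).

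In particular, suppose that $f$ is proportional to $f_0\cdot\one_A$, where $f_0$ is a log-concave function that we can evaluate and $A$ is an unknown convex set. Then $f$ can be learned from its samples alone within these bounds, however small the mass of $A$ is.
\end{corollary}

\subsection{Our Approach}

The natural way to reduce a class of distributions to few parameters is to smooth the density, as Birg\'e's histograms do. This is too costly here. A constant fraction of the cube $[0,1]^d$ lies within distance $1/d$ of its boundary, and a grid that resolves this layer has $d^{\Omega(d)}$ cells.

We smooth a \emph{map} instead. Let $\Phi$ be the triangular (Knothe) map that sends a standard Gaussian vector to a uniform point of $K$. We average $\Phi$ over Gaussian perturbations of its input, of variance about $\eps/d$ per coordinate. The averaged map still takes values in $K$, because $K$ is convex. Its Jacobian obeys the same lower bound as that of $\Phi$ up to a factor $e^{-\eps}$, because the logarithm of the determinant is concave on triangular matrices with positive diagonal. So the averaged map generates an accurate approximation of $K$. It is also extremely close to a polynomial of degree $k=O((d/\eps)\log(d/\eps))$, and such a polynomial has only $(O(k/d))^d$ coefficients.

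It remains to find such a polynomial efficiently. We ask for a triangular map whose Jacobian is large enough and whose values lie in $K$. Both requirements are convex in the map. The first one we can check ourselves. The second one seems to require a separation oracle for $K$, which samples do not provide. Our observation is that the \emph{average} violation of this requirement is a linear function of the unknown density. Indeed, the amount by which a point $x$ sticks out of $K$ is
\[
(\|x\|_K-1)_+=\int_1^\infty \one[x\notin sK]\,ds ,
\]
and we can sample from each dilate $sK$. A triangular map is easy to invert, so we can evaluate the density that our current map generates. Evaluating it at a randomly dilated sample gives an unbiased estimate of the gradient of the average violation. Stochastic gradient descent then finds an accurate generator.

\subsection{Discussion}

Our algorithm never decides whether any particular point is outside $K$. It uses only an average over the points produced by the current generator. The work is divided between a routine that measures what is wrong with a hypothesis and a simple learner that acts on the measurements, somewhat as a tester guides the learner in \cite{DDS12}.

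Several ingredients are borrowed. Triangular maps and the concavity of their Jacobians go back to Knothe's proof of the Brunn--Minkowski inequality \cite{Kno57}. Polynomial triangular maps are a standard tool in Bayesian computation \cite{EM12,MMPS16}. It is known that fitting them is a convex problem when the target is log-concave and its density can be evaluated everywhere \cite{KMMC15,MMPS16}. The error bounds that we know for such maps assume regularity of the target \cite{WM22,BHKMS23}. Gaussian smoothing as a route to low-degree approximation is familiar from the work of Klivans, O'Donnell and Servedio \cite{KOS08}, who apply it to indicator functions of convex sets. Our descent analysis is the usual one \cite{NJLS09}. To our knowledge, the new steps are the smoothing of the map, which needs no regularity (Lemma~\ref{lem:smooth}), and the gradient estimate from positive examples alone (Section~\ref{ssec:correct}).

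\section{Preliminaries}\label{sec:prelims}

\subsection{Notation and Problem Statement}

A convex body is a compact convex set with nonempty interior. We write $|x|$ for the Euclidean norm and $B$ for the Euclidean unit ball. If $0$ is interior to $K$, the gauge of $K$ is $\|x\|_K=\inf\{s>0: x\in sK\}$. For $y\in\R^d$ we write $y_{<j}=(y_1,\dots,y_{j-1})$, and similarly $y_{\le j}$. A map $\Phi$ is \emph{triangular} if $\Phi_j(y)$ depends only on $y_{\le j}$. We use $\gamma$ for both the standard Gaussian measure and its density. Throughout, $Y$ and $Z$ are standard Gaussian vectors.

\medskip\noindent\textbf{Learning convex bodies.}
Given $\eps$ and independent uniform samples from $K$, the goal is to find $H$ with $\vol(H\triangle K)\le\eps\cdot\vol(K)$. The total variation distance between the two uniform distributions is then
\[
1-\frac{\vol(H\cap K)}{\max\{\vol(H),\vol(K)\}}\le\eps .
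\]
We count operations on real numbers. Arithmetic, comparisons, $\exp$, $\log$, and drawing a uniform or Gaussian random number each have unit cost.

\subsection{Basic Tools}\label{ssec:tools}

\noindent\textbf{Gaussian smoothing.}
For $\sigma\in(0,1)$ let $\rho=e^{-\sigma}$ and $\tau=\sqrt{1-\rho^2}$, and define
\[
T_\sigma\phi(y)=\E\,\phi(\rho y+\tau Z).
\]
Let $H_\alpha$ be the Hermite polynomials, normalized to be orthonormal in $L^2(\gamma)$, and let $|\alpha|$ denote the total degree. We use the classical identities \cite{Jan97}
\begin{equation}\label{eq:hermite}
T_\sigma H_\alpha=e^{-\sigma|\alpha|}H_\alpha,\qquad
\sum_\alpha\theta^{|\alpha|}H_\alpha(y)^2=(1-\theta^2)^{-d/2}\exp\Big(\frac{\theta|y|^2}{1+\theta}\Big)\quad(0<\theta<1).
\end{equation}

\begin{fact}\label{fact:gauss}
(a) If $|\phi|\le R$, then $T_\sigma\phi$ is smooth, and $|\partial_jT_\sigma\phi|$ and $|\partial_j^2T_\sigma\phi|$ are at most $R/\sigma$.

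(b) If $k\ge d$, then $\sum_{|\alpha|\le k}H_\alpha(y)^2\le e^d\,(2k/d)^{d/2}\,e^{|y|^2/2}$.
\end{fact}

\begin{proof}
Differentiating the Gaussian kernel shows that the two derivatives in (a) are
\[
(\rho/\tau)\,\E[\phi(\rho y+\tau Z)Z_j]\qquad\text{and}\qquad(\rho/\tau)^2\,\E[\phi(\rho y+\tau Z)(Z_j^2-1)].
\]
Now use $(\rho/\tau)^2=1/(e^{2\sigma}-1)\le1/(2\sigma)$. For (b), take $\theta=e^{-d/k}$ in (\ref{eq:hermite}). Then $\theta^{|\alpha|}\ge e^{-d}$ for $|\alpha|\le k$, and $1-\theta^2\ge d/(2k)$.
\end{proof}

\noindent\textbf{Rounding.}
Our second tool gives a crude first approximation of $K$. It follows from standard results, and we prove it in Appendix~\ref{app:round}.

\begin{lemma}\label{lem:round}
Using $2^{O(d)}$ samples and time, one can compute an affine change of coordinates and a polytope $Q$. The polytope is given as the convex hull of $2^{O(d)}$ points and has $0$ in its interior. With probability at least $9/10$, in the new coordinates,
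\begin{equation}\label{eq:round}
\tfrac12B\subseteq K\subseteq 5d\,B\qquad\text{and}\qquad 2K\subseteq Q\subseteq 8K .
\end{equation}
Given $x$, in expected time $2^{O(d)}$ one can decide whether $x\in Q$ and, if not, find a vector $\xi(x)$ with $\ip{\xi(x)}{x}\ge2\ge\max_{z\in Q}\ip{\xi(x)}{z}$.
\end{lemma}

\noindent\textbf{Choosing a hypothesis.}
A \emph{candidate} is a pair $(q,v)$, where $v>0$ and $q$ is a function with $0\le q\le1/v$ and $\int q\le1$. It comes with routines that evaluate $q$ and sample from $q$; the sampler reports failure with probability $1-\int q$. The set of the candidate is
\[
H(q,v)=\{x:q(x)\ge1/(2v)\}.
\]
An affine change of coordinates takes candidates to candidates, after $q$ and $v$ are rescaled by its determinant. We call a candidate \emph{$\eps$-good} if
\[
v\le\vol(K)\qquad\text{and}\qquad\vol(H(q,v)\triangle K)\le134\,\eps\cdot\vol(K).
\]
The following lemma is proved in Appendix~\ref{app:choose}.

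\begin{lemma}\label{lem:choose}
Let $\eps\le1/1000$, and suppose that a list of $M$ candidates contains an $\eps$-good one. With $O(\eps^{-2}\log(M/\delta))$ samples from $K$, and as many calls to the routines of each candidate, one can select a candidate such that the following holds with probability $1-\delta$. Its set $H$ satisfies $\vol(H\triangle K)\le 408\,\eps\cdot\vol(K)$, and a uniform point of $H$ can be drawn with $O(1/\eps)$ expected calls.
\end{lemma}

\section{Learning Convex Bodies}\label{sec:learning}

In Section~\ref{ssec:warm} we show that every convex body has a smooth and accurate generator. In Section~\ref{ssec:main} we describe the space that we search and state the guarantees of the learner and of its subroutine. The learner is analyzed in Section~\ref{ssec:alg} and the subroutine in Section~\ref{ssec:correct}.

\subsection{Warm-up: A smooth generator}\label{ssec:warm}

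We first recall the Knothe map $\Phi$ from $\gamma$ to the uniform distribution on $K$. Let $K_j$ be the projection of $K$ onto the first $j$ coordinates. The marginal density of these coordinates is positive and continuous on the interior of $K_j$. So, for $x_{<j}$ in the interior of $K_{j-1}$, the conditional density $f_j(\cdot\mid x_{<j})$ of the $j$-th coordinate is positive and continuous on an open interval of full mass. Define $\Phi_j(y)$ recursively by
\[
\int_{-\infty}^{\Phi_j(y)}f_j\big(s\mid\Phi_{<j}(y)\big)\,ds=\Pr[Z_1\le y_j].
\]
Then $\Phi$ is triangular and takes values in $K$. Moreover, $\Phi_j$ is increasing and differentiable in $y_j$, with $\partial_j\Phi_j(y)=\gamma(y_j)/f_j(\Phi_j(y)\mid\Phi_{<j}(y))$. The conditional densities multiply to $1/\vol(K)$, so
\begin{equation}\label{eq:knothe}
\prod_{j=1}^d\partial_j\Phi_j(y)=\vol(K)\,\gamma(y)\qquad\text{for all }y .
\end{equation}

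\begin{lemma}\label{lem:smooth}
The map $\bar\Phi=T_\sigma\Phi$ is triangular, and for every $y\in\R^d$,
\[
\bar\Phi(y)\in K,\qquad \partial_j\bar\Phi_j(y)\ge0\ \text{ for all }j,\qquad
\prod_{j=1}^d\partial_j\bar\Phi_j(y)\ge e^{-2\sigma d}\,\vol(K)\,\gamma(y).
\]
\end{lemma}

\begin{proof}
Triangularity is clear, and $\bar\Phi(y)$ is an average of points of $K$. Put $Y'=\rho y+\tau Z$. The difference quotients of $\Phi_j$ in $y_j$ are nonnegative, so Fatou's lemma gives $\partial_j\bar\Phi_j(y)\ge\rho\,\E\,\partial_j\Phi_j(Y')\ge0$. By H\"older's inequality, Jensen's inequality and (\ref{eq:knothe}),
\[
\prod_j\E\,\partial_j\Phi_j(Y')\ \ge\ \Big(\E\Big[\prod_j\partial_j\Phi_j(Y')^{1/d}\Big]\Big)^d\ \ge\ \vol(K)\exp\big(\E\ln\gamma(Y')\big).
\]
Finally, $\E|Y'|^2=\rho^2|y|^2+\tau^2d\le|y|^2+2\sigma d$. Hence $\E\ln\gamma(Y')\ge\ln\gamma(y)-\sigma d$, and the factor $\rho^d=e^{-\sigma d}$ accounts for the rest.
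\end{proof}

For $\sigma=\eps/(2d)$, the lemma says that $\bar\Phi(Y)$ always lies in $K$ and has density at most $e^\eps/\vol(K)$. These two properties force its law to be $\eps$-close to uniform on $K$. Our algorithm searches for a map that has both properties approximately.

\subsection{Main Result: Learning by correcting a generator}\label{ssec:main}

From now on $\eps\le1/1000$. We fix the parameters
\[
\sigma=\frac{\eps}{2d},\quad
r=\sqrt{2d+4\ln(1/\eps)},\quad
\eta=\frac{\eps^2}{20d^2r},\quad
m=\Big\lceil\frac{10dr}{\eta\sigma}\Big\rceil,\quad
h=\frac{2r}{m},\quad
\lambda=\frac{2d}{\eps},\quad
\Gamma=\frac{2d}{\eps h\eta}.
\]
All of them, and their reciprocals, are at most $\poly(d/\eps)$. Let $D=rB$. Markov's inequality applied to $e^{|Y|^2/4}$ gives
\begin{equation}\label{eq:ball}
\Pr[Y\notin D]\le2^{d/2}e^{-r^2/4}\le\eps .
\end{equation}

\noindent\textbf{Tables.}
To make inversion easy, we use maps whose $j$-th coordinate is piecewise linear in $y_j$. Let $s_i=-r+ih$ for $0\le i\le m$. Let $w_i$ be the function on $[-r,r]$ that equals $1$ at $s_i$, vanishes at the other grid points, and is linear in between. Let $I=\{1,\dots,d\}\times\{0,\dots,m\}$.

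A \emph{table} is a function $u\in L^2(\gamma;\R^I)$ whose entry $u_{j,i}$ depends only on $y_{<j}$. It defines the triangular map $\Psi_u$ on $[-r,r]^d$ given by
\[
\Psi_{u,j}(y)=\sum_{i=0}^m w_i(y_j)\,u_{j,i}(y_{<j}).
\]
The \emph{slopes} of $u$ at $y$ are the numbers
\[
a_{j,i}(u;y)=\frac{u_{j,i}(y_{<j})-u_{j,i-1}(y_{<j})}{h},\qquad 1\le j\le d,\quad 1\le i\le m.
\]
We write $a_j(u;y)=a_{j,i}(u;y)$ for the first $i$ with $y_j\in[s_{i-1},s_i]$. For fixed $y$, all of these quantities are linear in the vector $u(y)\in\R^I$. We write $\|\cdot\|$ and $\ip{\cdot}{\cdot}_\gamma$ for the norm and inner product of $L^2(\gamma;\R^I)$.

Set
\[
k=\Big\lceil\frac1\sigma\ln\frac{5d\sqrt{|I|}\,\Gamma}{\eps}\Big\rceil=O\Big(\frac d\eps\log\frac d\eps\Big),
\]
and note that $k\ge d$. Let $\cP$ be the space of tables whose entries are polynomials of degree at most $k$, and let $\Pi$ be the orthogonal projection onto $\cP$. An orthonormal basis of $\cP$ consists of the tables $e_\nu$, $\nu=(j,i,\alpha)$ with $|\alpha|\le k$, whose only nonzero entry is $H_\alpha(y_{<j})$ in position $(j,i)$. The dimension of $\cP$ is
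\[
N\le|I|\binom{d+k}{d}\le|I|\,(2ek/d)^d .
\]

The table that the algorithm competes with is
\[
u^*_{j,i}(y_{<j})=\bar\Phi_j(y_{<j},s_i)+2\eta s_i,\qquad\text{with projection}\qquad p^*=\Pi u^*.
\]

\begin{lemma}\label{lem:comparator}
Assume (\ref{eq:round}). For every $y\in D$:
\begin{enumerate}
\item[(i)] all slopes of $u^*$ at $y$ are at least $2\eta$;
\item[(ii)] $\prod_ja_j(u^*;y)\ge e^{-\eps}\,\vol(K)\,\gamma(y)$;
\item[(iii)] $\Psi_{u^*}(y)$ is within distance $3\eta r\sqrt d$ of $K$.
\end{enumerate}
Moreover, $\|p^*\|\le6d\sqrt{|I|}$ and $\|u^*-p^*\|\le\eps/\Gamma$.
\end{lemma}

\begin{proof}
Item (i) holds because $\bar\Phi_j$ is nondecreasing in $y_j$. We have $|\Phi_j|\le5d$ and $h\cdot5d/\sigma\le\eta$. By Fact~\ref{fact:gauss}(a), each of $\bar\Phi_j$ and $\partial_j\bar\Phi_j$ therefore changes by at most $\eta$ as $y_j$ ranges over one grid cell. The mean value theorem gives $a_j(u^*;y)\ge\partial_j\bar\Phi_j(y)-\eta+2\eta$, and (ii) follows from Lemma~\ref{lem:smooth}. Also $|\Psi_{u^*,j}(y)-\bar\Phi_j(y)|\le\eta+2\eta r\le3\eta r$, which gives (iii).

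Each entry of $u^*$ is bounded by $5d+2\eta r\le6d$, which gives the bound on $\|p^*\|$. Up to an additive constant, $u^*_{j,i}$ is $T_\sigma$, acting on $j-1$ variables, applied to the function $y_{<j}\mapsto\E\,\Phi_j(y_{<j},\rho s_i+\tau Z_1)$. This function is bounded by $5d$. By (\ref{eq:hermite}), the part of $u^*_{j,i}$ of degree above $k$ has norm at most $5d\,e^{-\sigma k}$. So $\|u^*-p^*\|\le5d\sqrt{|I|}\,e^{-\sigma k}\le\eps/\Gamma$.
\end{proof}

\noindent\textbf{From a table to a candidate.}
The algorithm tries many guesses $v$ for the volume. We call $v$ \emph{correct} if
\[
e^{-3\eps}\,\vol(K)\le v\le e^{-2\eps}\,\vol(K).
\]
Fix any guess $v$ and any $p\in\cP$. We divide the points $y\in D$ into four types, using the first description that applies.
\begin{enumerate}
\item[] \emph{Type 1:} some slope of $p$ at $y$ is less than $\eta$.
\item[] \emph{Type 2:} $\prod_ja_j(p;y)<v\,\gamma(y)$.
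\item[] \emph{Type 3:} $\Psi_p(y)\notin Q$.
\item[] \emph{Type 4:} all other points. We denote this set by $G_p$.
\end{enumerate}
The type of a point can be computed without knowing $K$.

If $y\in G_p$, then for each $j$ the function $s\mapsto\Psi_{p,j}(y_{<j},s)$ is strictly increasing on all of $[-r,r]$. So $\Psi_p$ is injective on $G_p$. Given $x$, we can find its preimage in $G_p$, or learn that there is none, by solving for $y_1,y_2,\dots,y_d$ in turn and then computing the type of $y$. Changing variables one coordinate at a time shows that $\Psi_p$ pushes the restriction of $\gamma$ to $G_p$ forward to the measure with density
\[
q_p(x)=\frac{\gamma(y)}{\prod_ja_j(p;y)}\quad\text{if }x=\Psi_p(y)\text{ with }y\in G_p,\qquad q_p(x)=0\quad\text{otherwise.}
\]
We have $q_p\le1/v$, and $q_p$ vanishes outside $Q$. Thus $(q_p,v)$ is a candidate. Its routines take expected time $2^{O(d)}N$.

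Assume (\ref{eq:round}), and let $V(x)=(\|x\|_K-1)_+$. This function is convex and vanishes on $K$. It is $2$-Lipschitz because $K\supseteq\frac12B$. We measure the quality of $p$ by
\[
\err(p)=\gamma(D\setminus G_p)+\frac d\eps\,\E\big[\one_{G_p}(Y)\,V(\Psi_p(Y))\big].
\]

\begin{lemma}\label{lem:good}
Assume (\ref{eq:round}). If $v$ is correct and $\err(p)\le30\eps$, then $(q_p,v)$ is $\eps$-good.
\end{lemma}

\begin{proof}
Write $q=q_p$, $H=H(q,v)$ and $K^+=(1+\eps/d)K$. Then $\vol(K^+)\le e^\eps\vol(K)\le e^{4\eps}v$. Outside $K^+$ we have $V>\eps/d$. By Markov's inequality and (\ref{eq:ball}),
\[
\int_{\R^d\setminus K^+}q\le30\eps\qquad\text{and}\qquad\int_{K^+}q\ge1-\eps-\err(p)\ge1-31\eps .
\]
The first bound gives $\vol(H\setminus K^+)\le60\eps v$. The second gives
\[
\int_{K^+}(1/v-q)\le e^{4\eps}-1+31\eps\le36\eps.
\]
The integrand here is nonnegative, and it exceeds $1/(2v)$ outside $H$. So $\vol(K^+\setminus H)\le72\eps v$. Adding $\vol(K^+\setminus K)\le2\eps\cdot\vol(K)$ and using $v\le\vol(K)$ completes the proof.
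\end{proof}

We can now state the guarantee of the learner.

\begin{theorem}[Main]\label{thm:learn}
The algorithm {\tt Learn-body} draws $2^{O(d)}(k/d)^{d/2}\,\poly(1/\eps)$ samples and runs in expected time $2^{O(d)}(k/d)^{3d/2}\,\poly(1/\eps)$. It outputs a list of $\poly(d/\eps)$ candidates. With probability at least $4/5$, one of them is $\eps$-good.
\end{theorem}

The learner relies on a subroutine {\tt Correct}, which is described and analyzed in Section~\ref{ssec:correct}. Put
\[
\Lambda=e^{2d}(2k/d)^{d/2}\eps^{-2},\qquad W^2=2\Lambda\big(\Gamma^2+64\,d\,9^d\lambda^2/\eta^2\big).
\]

\begin{theorem}\label{thm:correct}
The routine {\tt Correct}$(p,v)$ draws one sample from $K$, runs in expected time $2^{O(d)}N$, and returns a random table $\widehat g\in\cP$. If (\ref{eq:round}) holds and $v$ is correct, then for every $p\in\cP$:
\begin{itemize}
\item (Progress) $\ip{\E\,\widehat g}{p-p^*}_\gamma\ge\err(p)-2\eps$;
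\item (Second moment) $\E\|\widehat g\|^2\le W^2$.
\end{itemize}
\end{theorem}

\subsection{Algorithm {\tt Learn-body} and its analysis}\label{ssec:alg}

\noindent\fbox{\begin{minipage}{0.97\textwidth}
{\tt Learn-body}

\smallskip
\textbf{Inputs:} $\eps\le1/1000$; uniform samples from a convex body $K\subset\R^d$.
\begin{enumerate}
\item Compute the coordinates and the polytope $Q$ of Lemma~\ref{lem:round}. Work in these coordinates.
\item Set $\beta=\eps/W^2$ and $T=\lceil36d^2|I|W^2/\eps^2\rceil$.
\item For each $v=2^{-d}\vol(B)\,e^{(\ell-3)\eps}$, where $\ell=0,1,\dots,\lceil d\ln(10d)/\eps\rceil$:
\begin{enumerate}
\item Set $p_0=0$. For $t=0,\dots,T-1$, set $p_{t+1}=p_t-\beta\cdot{\tt Correct}(p_t,v)$.
\item Choose $t$ uniformly from $\{0,\dots,T-1\}$, and add $(q_{p_t},v)$ to the list.
\end{enumerate}
\item Output the list, in the original coordinates.
\end{enumerate}
\end{minipage}}

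\bigskip

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
We condition on (\ref{eq:round}), which has probability at least $9/10$. Then $2^{-d}\vol(B)\le\vol(K)\le(5d)^d\vol(B)$, so one of the guesses in Step~3 is correct. Consider the iteration for that guess. Each call to {\tt Correct} uses a fresh sample and fresh randomness. By Theorem~\ref{thm:correct},
\[
\E\|p_{t+1}-p^*\|^2\le\E\|p_t-p^*\|^2-2\beta\big(\E\,\err(p_t)-2\eps\big)+\beta^2W^2 .
\]
Summing over $t$ and using $\|p^*\|^2\le36d^2|I|$, we get
\[
\frac1T\sum_{t=0}^{T-1}\E\,\err(p_t)\le2\eps+\frac{\beta W^2}{2}+\frac{\|p^*\|^2}{2\beta T}\le3\eps .
\]
By Markov's inequality, the table chosen in Step~3(b) has $\err\le30\eps$ with probability at least $9/10$. In that case Lemma~\ref{lem:good} shows that its candidate is $\eps$-good. The overall success probability is at least $(9/10)^2>4/5$.

Step~1 uses $2^{O(d)}$ samples and time. Step~3 makes $\poly(d/\eps)\cdot T$ calls to {\tt Correct}, and $T=2^{O(d)}(k/d)^{d/2}\poly(1/\eps)$. Each call uses one sample and expected time $2^{O(d)}N=2^{O(d)}(k/d)^d\poly(1/\eps)$. This gives the stated bounds.
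\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run {\tt Learn-body} with accuracy $\eps/500$, independently $O(\log(1/\delta))$ times. With probability at least $1-\delta/2$, the union of the lists contains an $(\eps/500)$-good candidate. Apply Lemma~\ref{lem:choose} to this union, with confidence $1-\delta/2$. Since $k/d=O(\log(d/\eps)/\eps)$, all the bounds follow once $C$ is large enough.
\end{proof}

Corollary~\ref{cor:lc} is deduced from Theorem~\ref{thm:main} in Appendix~\ref{app:lc}.

\subsection{Computing a correction from one sample}\label{ssec:correct}

In this section we describe {\tt Correct} and prove Theorem~\ref{thm:correct}. At a point of type 1, 2 or 3, the table $p$ violates a constraint that we know, and we can write down a separating direction. At a point of type 4 the right direction is the gradient of $V$, which we do not know. We estimate its contribution from a sample.

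For $y\in D\setminus G_p$ we define a vector $g(y)\in\R^I$ by specifying its inner product with $u(y)$, for an arbitrary table $u$:
\[
\ip{g(y)}{u(y)}=
\begin{cases}
-a_{j,i}(u;y)/\eta & \text{(type 1), for the first }(j,i)\text{ with }a_{j,i}(p;y)<\eta,\\[2pt]
-\frac1\eps\sum_j a_j(u;y)/a_j(p;y) & \text{(type 2)},\\[2pt]
2\,\ip{\xi(\Psi_p(y))}{\Psi_u(y)} & \text{(type 3)}.
\end{cases}
\]
Here $\xi$ is the separating vector of Lemma~\ref{lem:round}. For $\nu=(j,i,\alpha)$ we also define
\[
F_\nu(x)=q_p(x)\,w_i(y_j)\,H_\alpha(y_{<j})\quad\text{if }x=\Psi_p(y)\text{ with }y\in G_p,\qquad F_\nu(x)=0\quad\text{otherwise.}
\]

\noindent\fbox{\begin{minipage}{0.97\textwidth}
{\tt Correct}$(p,v)$

\smallskip
\textbf{Inputs:} a table $p\in\cP$; a guess $v$; one uniform sample $X$ from $K$.
\begin{enumerate}
\item Draw $Y\sim\gamma$. For each $\nu$, set $A_\nu=\ip{g(Y)}{e_\nu(Y)}$ if $Y\in D\setminus G_p$, and $A_\nu=0$ otherwise.
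\item Draw $S$ uniformly from $[1,9]$ and $U$ uniformly from $[-\eta,\eta]^d$. Let $U^{j,\pm}$ be $U$ with its $j$-th coordinate replaced by $\pm\eta$.
\item For each $\nu=(j,i,\alpha)$, set
\[
B_\nu=\frac{4\lambda v}{\eta}\,S^d\Big(F_\nu(SX-U^{j,-})-F_\nu(SX-U^{j,+})\Big).
\]
\item Return $\widehat g=\sum_\nu(A_\nu+B_\nu)\,e_\nu$.
\end{enumerate}
\end{minipage}}

\bigskip

\begin{proof}[Proof of Theorem~\ref{thm:correct}]
The routine computes the type of one point, inverts $\Psi_p$ at $2d$ points, and evaluates the basis tables at these points. This takes expected time $2^{O(d)}N$. For the rest of the proof we assume (\ref{eq:round}) and that $v$ is correct. We put $\kappa=v/\vol(K)$, so that $1/2\le\kappa\le1$.

Let $\bar V(x)=\E\,V(x+U)$. This function is convex and $2$-Lipschitz, and $|\bar V-V|\le2\eta\sqrt d$. It is continuously differentiable, with
\begin{equation}\label{eq:grad}
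\partial_j\bar V(x)=\frac1{2\eta}\,\E\big[V(x+U^{j,+})-V(x+U^{j,-})\big].
\end{equation}
For the analysis, we extend $g$ to all of $\R^d$. We set $g(y)=0$ outside $D$, and
\[
\ip{g(y)}{u(y)}=\kappa\lambda\,\ip{\nabla\bar V(\Psi_p(y))}{\Psi_u(y)}\qquad\text{for }y\in G_p .
\]

We first note that $|g(y)|\le\Gamma$ everywhere. By (\ref{eq:round}), a vector $\xi=\xi(x)$ satisfies $\ip{\xi}{z}\le1$ for all $z\in K$, and hence $|\xi|\le2$. Also $\sum_iw_i(y_j)^2\le1$. So for the four types, $|g(y)|$ is at most $\sqrt2/(h\eta)$, $\sqrt{2d}/(\eps h\eta)$, $4$ and $2\lambda$ respectively. Each of these is at most $\Gamma$.

The progress property follows from two claims. The first says that $g$ points from $u^*$ toward $p$.

\begin{claim}\label{claim:progress}
$\ip{g}{p-u^*}_\gamma\ge\err(p)-\eps$.
\end{claim}

\begin{proof}
Fix $y\in D$, and let $\Delta=\ip{g(y)}{p(y)-u^*(y)}$. We use Lemma~\ref{lem:comparator} for each type in turn.

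For type 1, item (i) gives $\Delta=(a_{j,i}(u^*;y)-a_{j,i}(p;y))/\eta\ge1$.

For type 2, the slopes of both tables are positive. The inequality $t-1\ge\ln t$ and item (ii) give
\[
\Delta=\frac1\eps\sum_j\Big(\frac{a_j(u^*;y)}{a_j(p;y)}-1\Big)\ge\frac1\eps\ln\frac{\prod_ja_j(u^*;y)}{\prod_ja_j(p;y)}\ge\frac1\eps\ln\frac{e^{-\eps}\vol(K)}{v}\ge1 .
\]

For type 3, write $\xi=\xi(\Psi_p(y))$. Then $\ip{\xi}{\Psi_p(y)}\ge2$, while item (iii) gives $\ip{\xi}{\Psi_{u^*}(y)}\le1+6\eta r\sqrt d\le3/2$. So $\Delta\ge1$.

For type 4, item (iii) gives $V(\Psi_{u^*}(y))\le6\eta r\sqrt d$. By the convexity of $\bar V$,
\[
\Delta\ge\kappa\lambda\big(\bar V(\Psi_p(y))-\bar V(\Psi_{u^*}(y))\big)\ge\kappa\lambda\big(V(\Psi_p(y))-10\eta r\sqrt d\big)\ge\frac d\eps\,V(\Psi_p(y))-\eps .
\]
Integrating these four bounds against $\gamma$ proves the claim.
\end{proof}

The second claim says that the routine is unbiased, although it knows neither $V$ nor $\vol(K)$.

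\begin{claim}\label{claim:unbiased}
$\E\,\widehat g=\Pi g$.
\end{claim}

\begin{proof}
Fix $\nu=(j,i,\alpha)$. Clearly $\E A_\nu$ is the contribution of $D\setminus G_p$ to $\ip{g}{e_\nu}_\gamma$. After the substitution $x=\Psi_p(y)$, the contribution of $G_p$ is
\[
\kappa\lambda\int F_\nu(x)\,\partial_j\bar V(x)\,dx .
\]
We show that this equals $\E B_\nu$.

For $z\in9K$ we have
\[
V(z)=8-\int_1^9\one[z\in sK]\,ds=8-8\Pr[z\in SK].
\]
The function $F_\nu$ vanishes outside $Q\subseteq8K$. The vectors $U^{j,\pm}$ lie in $K$, because $\eta\sqrt d\le1/2$. So wherever $F_\nu(x)\ne0$, both points in (\ref{eq:grad}) lie in $9K$, and
\[
\partial_j\bar V(x)=\frac4\eta\,\E\Big[\one[x+U^{j,-}\in SK]-\one[x+U^{j,+}\in SK]\Big].
\]
For any integrable $F$, any $s>0$ and any vector $z$,
\begin{equation}\label{eq:dilate}
\int F(x)\,\one[x+z\in sK]\,dx=s^d\,\vol(K)\,\E\,F(sX-z).
\end{equation}
Combining the last two displays gives
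\[
\int F_\nu\,\partial_j\bar V=\frac{4\,\vol(K)}\eta\,\E\Big[S^d\big(F_\nu(SX-U^{j,-})-F_\nu(SX-U^{j,+})\big)\Big].
\]
Multiplying by $\kappa\lambda=\lambda v/\vol(K)$ gives $\E B_\nu$, as required.
\end{proof}

Since $p-p^*\in\cP$, the two claims and Lemma~\ref{lem:comparator} give
\[
\ip{\E\,\widehat g}{p-p^*}_\gamma=\ip{g}{p-p^*}_\gamma\ge\ip{g}{p-u^*}_\gamma-\Gamma\,\|u^*-p^*\|\ge\err(p)-2\eps .
\]

It remains to bound the second moment. We have $e^{r^2/2}=e^d\eps^{-2}$. So Fact~\ref{fact:gauss}(b) shows that, for every $y\in D$ and every $j$,
\[
\sum_{|\alpha|\le k}H_\alpha(y_{<j})^2\le\Lambda.
\]
It follows that $\sum_\nu A_\nu^2\le\Gamma^2\Lambda$. It also follows that $\sum_{i,\alpha}F_{j,i,\alpha}(x)^2\le\Lambda\,q_p(x)^2$ for each $j$ and $x$. Now $\int q_p^2\le1/v$, because $q_p\le1/v$ and $\int q_p\le1$. Applying (\ref{eq:dilate}) to $q_p^2$ gives, for all $s\in[1,9]$ and all $z$,
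\[
s^{2d}\,\E\,q_p(sX-z)^2\le\frac{s^d}{v\cdot\vol(K)}\le\frac{9^d}{v^2}.
\]
Using $(a-b)^2\le2a^2+2b^2$ and summing over $j$, we obtain
\[
\sum_\nu\E B_\nu^2\le d\cdot\Big(\frac{4\lambda v}\eta\Big)^2\cdot4\Lambda\cdot\frac{9^d}{v^2}=\frac{64\,d\,9^d\lambda^2\Lambda}{\eta^2}.
\]
Hence $\E\|\widehat g\|^2\le2\sum_\nu\E A_\nu^2+2\sum_\nu\E B_\nu^2\le W^2$. This completes the proof of Theorem~\ref{thm:correct}.
\end{proof}

\section{Conclusions and future work}

We have shown that an arbitrary convex body can be learned in far less time than it takes for the convex hull of the samples to approach it. The method is to smooth a generator of the distribution rather than its density. This preserves convex constraints exactly and costs little entropy, so it may be useful for other shape restrictions as well.

Two gaps remain, and we have not been able to close either. The first is the factor $\log d$ in the base of our bounds. It arises because $p^*$ must approximate $u^*$ to within $1/\poly(d)$, which forces $\sigma k=\Omega(\log d)$. Removing it would give time $2^{O(d)}$ for constant error.

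The second is the need for density values in Corollary~\ref{cor:lc}. For a general log-concave density $f$, the natural measure of violation involves $\log f$, which is not linear in $f$. Our estimate of the gradient therefore has no direct analogue, and learning every log-concave density from its samples alone in time $d^{o(d)}$ is left open.

Finally, our hypothesis need not be convex, and our analysis assumes that the samples are exactly uniform. It would be interesting to obtain a proper learner, or a learner that tolerates noise, with a similar running time.

\appendix

\section{Rounding the body}\label{app:round}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Draw $n_0=2^{O(d)}$ samples. Choose affine coordinates in which their empirical mean is $0$ and their empirical covariance is the identity. Let $P$ be their convex hull and put $Q=8P$. Almost surely $0$ is interior to $Q$, and clearly $Q\subseteq8K$.

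For the analysis, we may assume that in the original coordinates $K$ has centroid $0$ and identity covariance. Then $B\subseteq K\subseteq(d+1)B$ by \cite[Theorem 4.1]{KLS95}. By Chebyshev's inequality, with probability at least $19/20$ the empirical mean $\mu$ satisfies $|\mu|\le1/4$ and the empirical covariance has all its eigenvalues in $[1/2,2]$. In the new coordinates, $K$ then contains the ball of radius $3/(4\sqrt2)>1/2$ about the origin. It lies in the ball of radius $\sqrt2(d+2)\le5d$.

Halfspaces have VC dimension $d+1$. By the $\eps$-net theorem \cite{HW87}, a sample of size $O((d/\theta)\log(1/\theta))$ meets every closed halfspace of mass at least $\theta$, with probability at least $19/20$. We take $\theta=2^{-d}/e$ and condition on this event too.

Let $x\in K$, in the original coordinates. Since $3\mu\in B\subseteq K$, the point $x'=(3\mu+x)/2$ lies in $K$. We have $\mu+(x-\mu)/4=x'/2$. Any closed halfspace containing $x'/2$ contains a set of the form $x'/2+(K\cap J)/2$, where $J$ is a halfspace whose boundary passes through the centroid $0$. This set lies in $K$. Gr\"unbaum's theorem \cite{Gru60} says that $\vol(K\cap J)\ge\vol(K)/e$, so the set has mass at least $\theta$. Thus every closed halfspace containing $x'/2$ contains a sample, which means that $x'/2\in P$. In the new coordinates this says that $K/4\subseteq P$, that is, $2K\subseteq Q$.

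Finally, given $x$, maximize $\ip{\xi}{x}$ subject to $\ip{\xi}{z}\le2$ for the $n_0$ points $z$ that generate $Q$. The optimum exceeds $2$ exactly when $x\notin Q$, and we let $\xi(x)$ be the lexicographically first optimal solution. A linear program with $d$ variables and $n_0$ constraints can be solved with $2^{O(d)}n_0$ expected arithmetic operations \cite{MSW96}.
\end{proof}

\section{Choosing a hypothesis}\label{app:choose}

\begin{proof}[Proof of Lemma~\ref{lem:choose}]
Consider a candidate $(q,v)$ with set $H$. Draw $x$ from $q$, and record $1/q(x)$ if the draw succeeds and $x\in H$, and $0$ otherwise. The recorded value lies in $[0,2v]$ and has mean $\vol(H)$. By Hoeffding's inequality and a union bound, with probability $1-\delta$ we obtain, for every candidate, estimates $\widehat a$ and $\widehat b\ge0$ such that
\[
\Big|\widehat a-\frac{\vol(H\cap K)}{\vol(K)}\Big|\le\eps\qquad\text{and}\qquad|\widehat b-\vol(H)|\le\eps v .
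\]
The estimate $\widehat a$ is the fraction of the samples from $K$ that fall in $H$. Among the candidates with $\widehat a\ge1-135\eps$, select one that minimizes $\widehat b+\eps v$.

An $\eps$-good candidate is eligible and has $\widehat b+\eps v\le(1+136\eps)\vol(K)$. So the selected candidate satisfies
\[
\vol(H\cap K)\ge(1-136\eps)\vol(K),\qquad
\max\{\vol(H),\,\eps v\}\le\widehat b+\eps v\le(1+136\eps)\vol(K).
\]
Therefore $\vol(H\triangle K)=\vol(H)+\vol(K)-2\vol(H\cap K)\le408\,\eps\cdot\vol(K)$.

To sample uniformly from $H$, draw $x$ from $q$ and, if $x\in H$, accept it with probability $1/(2v\,q(x))$. An accepted point is uniform on $H$. Each trial succeeds with probability $\vol(H)/(2v)=\Omega(\eps)$.
\end{proof}

\section{Log-concave distributions with density values}\label{app:lc}

\begin{proof}[Proof of Corollary~\ref{cor:lc}]
Let $\phi=(cf)^{-1/(d+1)}$, with values in $(0,\infty]$. It is the exponential of a convex function, so it is convex. Its perspective $(z,s)\mapsto s\,\phi(z/s)$ is then convex for $s>0$. Hence the set
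\[
K_f=\big\{(sx,s):x\in\R^d,\ 0<s\le(cf(x))^{1/(d+1)}\big\}\subset\R^{d+1}
\]
is convex. It is bounded, because a log-concave density is bounded and decays exponentially. It has positive volume, so its closure is a convex body.

The map $(x,s)\mapsto(sx,s)$ has Jacobian $s^d$. Under the uniform distribution on $K_f$, the vector $x$ therefore has density $f$, and given $x$, the number $s^{d+1}$ is uniform on $(0,cf(x)]$. So each pair $(X,cf(X))$, together with one uniform random number, yields a uniform sample from $K_f$.

Apply Theorem~\ref{thm:main} in dimension $d+1$ to obtain a set $H$. The output sampler draws $(z,s)$ uniformly from $H$ and returns $z/s$. Applying a map does not increase total variation distance, so the law of $z/s$ is within $\eps$ of $f$. Replacing $d$ by $d+1$ changes only the constant $C$.

If $f$ is proportional to $f_0\cdot\one_A$, then $f$ is log-concave and every sample lies in $A$. So $f_0(X)$ is the required value $cf(X)$.
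\end{proof}

\end{document}
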